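\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Li}{Li}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{Trees and the limit shape of counting polynomials}
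\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the coefficients of the Kac polynomial $A_d(q)$ of any wild quiver follow the Airy distribution when $d$ tends to infinity in a generic direction, as predicted by Hausel and Rodriguez-Villegas. The proof expresses the Taylor coefficients at $q=1$ through weighted counts of trees and graphs over the quiver. It also gives the asymptotics of $A_d(1)$, and proves a conjecture of Franzen and Weist on its growth rate.
\end{abstract}
\maketitle

\section{Introduction}

This paper describes the Kac polynomials of a fixed connected quiver $Q$ in large dimensions. We write $A_d(q)$ for the number of absolutely indecomposable representations of $Q$ over $\mathbb F_q$ with dimension vector $d$, up to isomorphism. This polynomial has nonnegative coefficients. So when it is nonzero, there is a random variable $X_d$ taking the value $j$ with probability $[q^j]A_d(q)/A_d(1)$. For indivisible $d$ the coefficients are the Betti numbers of a Nakajima quiver variety, in reverse order \cite{CBV,HRV}.

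Hausel and Rodriguez-Villegas showed that for complete graphs of growing size, with dimension one at each vertex, these numbers approach the Airy distribution. Reineke had found the same law for noncommutative Hilbert schemes \cite{Rei}. In \cite[\S4.5]{HRV} the law is predicted to be universal: it should appear for a fixed quiver whenever $d$ tends to infinity generically. The support given there is a saddle point heuristic. Even the size of $A_d(1)$ is the subject of a conjecture. Franzen and Weist \cite[Conjecture 10.1]{FW} expect $\frac1n\log A_{nd}(1)$ to converge to a continuous function of $d$, and they give a lower bound for Kronecker quivers. Their model was Douglas' conjecture on Euler characteristics of Kronecker moduli, a different invariant, for which see Okada's recent proof \cite{Oka}.

There is a known link between $q=1$ and trees. For the $g$-loop quiver, Kinser \cite{Kin} interpreted the leading coefficient in $g$ of $A_d(1)$ as a count of trees mapping to the quiver, each weighted by the inverse of its number of automorphisms. That coefficient was computed by Helleloid and Rodriguez-Villegas \cite{HeRV}, who also related higher derivatives to connected graphs. These results, like those of \cite{Hen}, fix $d$ and let the number of arrows grow. We expand Hua's formula into a similar but exact weighted count, which allows us to fix the quiver and let $d$ grow.

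Let $r$ be the number of vertices of $Q$. Call a vector \emph{regular} if some element of the Weyl group moves it to the interior of the fundamental cone. For wild $Q$, the regular vectors are open and dense in the closed cone spanned by the imaginary roots. Let $\cB$ be the area under a standard Brownian excursion; its law is the Airy distribution.

\begin{thmA}
Let $Q$ be wild and let $\delta$ be regular with $|\delta|=1$. There are constants $\kappa,C>0$ such that, as $|d|\to\infty$ and $d/|d|\to\delta$,
\[
\frac{X_d}{\sqrt{\kappa|d|^3}}\longrightarrow\cB
\]
in distribution and with all moments, and $A_d(1)\sim C\,|d|^{-(r+4)/2}e^{f(d)}$. Here $f$ is the function of Theorem B.
\end{thmA}

\begin{thmB}
For every $Q$ there is a continuous function $f\colon\R^r\to\R$ such that
\[
\lim_{n\to\infty}\tfrac1n\log A_{nd}(1)=f(d)
\]
for all imaginary roots $d$. On the fundamental cone it is given by the variational formula \eqref{eq:phi}.
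\end{thmB}

For any other $d\ne0$ we have $A_{nd}=0$ when $n\ge2$. So Theorem B proves the conjecture of Franzen and Weist in all cases where it has a meaning.

The weights of our trees have signs, which come from the vertices without loops. Section \ref{sec:trees} finds a singularity of the tree series by a maximum principle, which is not affected by these signs. Section \ref{sec:signs} cancels them in order to exclude competing singularities. The theorems are proved in Section \ref{sec:leading}, and we close with examples and with the directions that Theorem A leaves open.

\section{Background}

\subsection{Quivers and roots}
Let $I$ be the vertex set of $Q$. Loops and multiple arrows are allowed. For $i\neq j$ let $B_{ij}$ be the number of arrows between $i$ and $j$ in either direction, and let $B_{ii}=2g_i-2$ if $i$ has $g_i$ loops. Inequalities between vectors are coordinatewise, $|z|=\sum|z_i|$, and $\one=(1,\dots,1)$.

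The Weyl group $W$ is generated by the reflections $d\mapsto d+(Bd)_ie_i$ at vertices without loops. Put
\[
\cF=\{d\in\R^I: d\ge0,\ Bd\ge0\},\qquad \cF^\circ=\{d\in\R^I: d>0,\ Bd>0\}.
\]
The quiver is wild exactly when $\cF^\circ\neq\emptyset$, and the regular vectors are those of $W\cF^\circ$. The imaginary roots are the $W$-translates of the nonzero integer points of $\cF$ with connected support. Kac \cite{Kac} showed that $A_d\ne0$ exactly when $d$ is a positive root. In that case $A_d$ has degree $1+\frac12d\cdot Bd$ and depends only on the $W$-orbit of $d$. Its coefficients are nonnegative by \cite{HLRV}.

\subsection{Hua's formula}
A \emph{label} is a pair $a=(i,k)$ with $i\in I$ and $k\ge1$. We call $k_a=k$ its \emph{level} and write $x_a=x_i^k$. For a function $z$ on labels put
\[
(Bz)_{ik}=\sum_jB_{ij}z_{jk},\quad (Mz)_{ik}=\sum_l\min(k,l)z_{il},\quad v(z)_i=\sum_kkz_{ik},\quad \|z\|=\sum_ak_a|z_a|.
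\]
The operators $B$ and $M$ are symmetric and commute. If $\|z\|<\infty$ and $g=Mz$, then with $g_{i0}=0$ we have
\begin{equation}\label{eq:M}
2g_{ik}-g_{i,k-1}-g_{i,k+1}=z_{ik},\qquad g_{ik}=v(z)_i-\sum_{l>k}(l-k)z_{il}.
\end{equation}
Let $m$ run over the finitely supported functions from labels to $\N=\{0,1,\dots\}$, and put $(q)_n=(1-q)\cdots(1-q^n)$. Hua's formula \cite{Hua}, with partitions recorded by their multiplicities, reads
\[
Z(x,q):=\sum_m\frac{q^{m\cdot BMm/2}\,x^{v(m)}}{\prod_a(q^{-1})_{m_a}}
=\exp\sum_{j\ge1}\sum_{d\ne0}\frac{A_d(q^j)\,x^{jd}}{j(q^j-1)}.
\]
Set $q=e^\hbar$ and write $\log Z=\sum_{s\ge0}\hbar^{s-1}F_s(x)$. In terms of the Bernoulli polynomials $\Ber_s$,
\begin{equation}\label{eq:Fs}
[x^d]F_s=\frac1{s!}\sum_{j\mid d}j^{s-2}A_{d/j}(1)\,\EE\Ber_s(X_{d/j}).
\end{equation}
Let $D=\sum_ix_i\partial/\partial x_i$. By \eqref{eq:Fs}, the series $F_0$ and $F_1+\frac12DF_0$ have nonnegative coefficients, and $[x^d]F_s=O(|d|^{2s}[x^d]F_0)$.

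\subsection{The Airy distribution}
Our graphs are connected and may have loops, multiple edges and numbered legs. Legs count towards valence, and automorphisms act on half-edges. For $2s-2+h>0$, let $e_{s,h}$ be the sum of $1/\#\Aut\Gamma$ over the trivalent graphs $\Gamma$ with first Betti number $s$ and $h$ legs. Put
\begin{equation}\label{eq:omega}
\beta=h+\tfrac32(s-1),\qquad \omega_s=\frac{e_{s,h}}{2^\beta\,\Gamma(\beta)}.
\end{equation}
A new leg can be attached to any of the $2\beta$ edges and legs, so $\omega_s$ does not depend on $h$. For instance $\omega_0=(2\pi)^{-1/2}$ and $\omega_1=1/4$.

The number of connected simple graphs with $n$ labeled vertices and $n-1+s$ edges is asymptotic to $\omega_s\,n!\,e^nn^{(3s-5)/2}$ \cite{Wri,JKLP}. It is also asymptotic to $n^{n-2+3s/2}\,\EE\cB^s/s!$ \cite{Spe}. Hence
\begin{equation}\label{eq:airy}
\EE\cB^s=s!\,\omega_s/\omega_0 .
\end{equation}
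Moreover $\EE\exp(c\cB^2)<\infty$ for small $c>0$. See \cite{Jan} for a survey of these facts.

\section{Counting Trees}\label{sec:trees}

\subsection{Trees and graphs over a quiver}
Put $\ell(y)=-\log(1-y)$. The \emph{tree equation}
\begin{equation}\label{eq:tree}
u=M\ell(y),\qquad y_a=x_ae^{(Bu)_a},
\end{equation}
has a unique solution in formal power series. It is a form of the $Q$-system of Kirillov and Reshetikhin, and Rodriguez-Villegas \cite{RV} used it to compute $A_d(1)$ for loop quivers. Given a solution, we set
\[
p_a=\frac{y_a}{1-y_a},\qquad L=1-MpB,\qquad G=BL^{-1}M,\qquad \tilde k_a=k_a+\sum_bG_{ab}p_bk_b,
\]
where $p$ acts by multiplication. We also set $V_\gamma^{(n)}(y)=\frac{\Ber_\gamma(1)}{\gamma!}\Li_{2-\gamma-n}(y)$. For $\gamma=0$ and $n=1,2,3$ this is $\ell(y)$, $p$ and $p(1+p)$.

We now let each vertex of a graph carry a \emph{mark} $\gamma\in\N$. The \emph{order} of the graph is its first Betti number plus the sum of its marks. The graph is \emph{reduced} if every vertex with mark $0$ has valence at least $3$.

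\begin{lemma}\label{lem:graphs}
Let $h\ge1$ and $2s-2+h>0$. Then
\begin{equation}\label{eq:graphs}
D^hF_s=\sum_\Gamma\frac1{\#\Aut\Gamma}\ \sum\ \prod_{\text{edges }ab}G_{ab}\prod_{\text{legs at }a}\tilde k_a\prod_{\text{vertices }a}V_\gamma^{(\mathrm{valence})}(y_a).
\end{equation}
Here $\Gamma$ runs over the finitely many reduced graphs of order $s$ with $h$ legs, and the inner sum is over all assignments of labels to vertices. Each $\Gamma$ has at most $2\beta$ edges and legs in total. Equality holds exactly when $\Gamma$ is trivalent with all marks $0$, and then $\Gamma$ has $2s-2+h$ vertices.
\end{lemma}

\begin{proof}
Euler's identity gives
\[
\sum_n\frac{y^n}{(q^{-1})_n}=\exp\sum_{j\ge1}\frac{y^j}{j(1-q^{-j})}=\exp\sum_\gamma\hbar^{\gamma-1}V^{(0)}_\gamma(y).
\]
So $Z$ is obtained by applying $\exp(\frac\hbar2\partial_z\cdot BM\partial_z)$ to $\exp\sum_{a,\gamma}\hbar^{\gamma-1}V^{(0)}_\gamma(x_ae^{z_a})$ and setting $z=0$. By Wick's formula and the exponential formula, $F_s$ is the sum over all graphs of order $s$, weighted by $1/\#\Aut\Gamma$, with edge weights $(BM)_{ab}$ and vertex weights $V_\gamma^{(\mathrm{valence})}(x_a)$. Each application of $D$ adds a leg of weight $k_a$.

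Following Wright \cite{Wri}, we repeatedly delete univalent vertices with mark $0$, and then suppress bivalent ones. The sum $z_a$ over the trees that hang by one edge from a vertex labeled $a$ satisfies $z=BM\ell(xe^z)$. So $z=Bu$, and restoring the deleted trees replaces $x_a$ by $y_a$. Restoring the bivalent vertices replaces $BM$ by $BM+BMpBM+\cdots=G$, and $k_a$ by $\tilde k_a$. This proves \eqref{eq:graphs}.

In a reduced graph the positive integers $2\gamma-2+\mathrm{valence}$ have sum $2s-2+h$. The number of edges is the number of vertices plus $s-1-\sum\gamma$. The remaining claims follow.
\end{proof}

\begin{example}
For $s=0$ the first paragraph of the proof counts trees. For the $g$-loop quiver an edge has weight $(2g-2)\min(k,l)$. The highest power of $g$ in $[x^d]F_0$ comes from the trees $T$ with $d$ vertices, all of level $1$. Its coefficient is $2^{d-1}\sum_T1/\#\Aut T$, which is the count of tree quivers in \cite{Kin}.
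\end{example}

Let $E$ be the Banach space of bounded functions on labels. Equation \eqref{eq:tree} is analytic on the open subset of $\C^I\times E$ where all $|x_i|<1$ and all $|y_a|<1$, and we only consider solutions in this set. There $y_a$ decays exponentially with the level. So $MpB$ is compact, and the linearization $L$ of the equation is Fredholm of index $0$. Where $L$ is invertible we have $G_{ab}=O(k_b)$, so the right side of \eqref{eq:graphs} converges and is analytic.

\subsection{Entropy}
For real $m,P\ge0$ put
\begin{equation}\label{eq:H}
\mathsf H(m,P)=\inf_{0<y<1}\bigl(-m\log y+P\ell(y)\bigr)=(m+P)\log(m+P)-m\log m-P\log P.
\end{equation}
This function is concave, homogeneous, and nondecreasing in both arguments. For $d\in\R^I_{\ge0}$ define
\begin{equation}\label{eq:phi}
\varphi(d)=\max\Bigl\{\mathcal S(\mu)=\sum_a\mathsf H\bigl(\mu_a,(BM\mu)_a\bigr)\ :\ \mu\ge0,\ BM\mu\ge0,\ v(\mu)\le d\Bigr\}.
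\end{equation}
The functional $\mathcal S$ is an entropy of the kind used by Yang and Yang \cite{YY}.

Taking $y=e^{-\sqrt k}$ in \eqref{eq:H} shows that the tails of $\mathcal S$ are uniformly small when $\|\mu\|$ is bounded. The same holds for each $(M\mu)_a$. By compactness for pointwise convergence, the maximum exists and $\varphi$ is upper semicontinuous. Since $\varphi$ is monotone and homogeneous, it is also lower semicontinuous. Thus $\varphi$ is continuous.

A \emph{critical datum} of direction $\delta\in\cF^\circ$ consists of a real solution $(x^*,u^*)$ of \eqref{eq:tree}, with $x^*=e^\xi$ and $\xi<0$, and a function $\mu>0$ such that
\[
v(\mu)=\delta,\qquad \mu_a=p^*_a\nu_a,\quad\text{where }\nu=BM\mu .
\]
Stars denote values at this solution. Note that $\inf\nu>0$, because $\nu_{ik}\to(B\delta)_i$ as $k\to\infty$.

\begin{prop}\label{prop:exist}
Every $\delta\in\cF^\circ$ is the direction of a critical datum, and any such datum satisfies $\varphi(\delta)=-\delta\cdot\xi$.
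\end{prop}

\begin{proof}
Given a datum, \eqref{eq:H} shows that every $\mu'$ allowed in \eqref{eq:phi} satisfies
\[
\mathcal S(\mu')\le-\mu'\cdot\log y^*+\mu'\cdot Bu^*=-v(\mu')\cdot\xi\le-\delta\cdot\xi,
\]
with equality for $\mu'=\mu$. This is the second claim.

For the first, let $\mu$ attain the maximum and put $\nu=BM\mu$. Let $\mu^{(k)}$ be the vector $\delta/k$ placed at level $k$. It is allowed and has $BM\mu^{(k)}>0$, so $\mathcal S(\mu)>0$.

We show that $\mu,\nu>0$. Suppose that exactly one of $\mu_{ik},\nu_{ik}$ vanishes, and replace $\mu$ by $(1-\epsilon)\mu+\epsilon\mu^{(k)}$. Every term of $\mathcal S$ keeps at least $1-\epsilon$ times its value, and the term at $(i,k)$ gains an amount of order $\epsilon\log(1/\epsilon)$. This contradicts maximality. If both vanish, then \eqref{eq:M} gives $-\nu_{i,k-1}-\nu_{i,k+1}=\sum_{j\ne i}B_{ij}\mu_{jk}$. So the vanishing spreads to adjacent levels and vertices, and $\mu=0$, which is false. We may therefore define $y_a=\mu_a/(\mu_a+\nu_a)\in(0,1)$.

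Next we show that $\rho=\delta-v(\mu)\ge0$ is zero. Let $I_0$ be the set of $j$ with $(Bv(\mu))_j=0$. For $j\in I_0$ we have $(B\rho)_j>0$. For $j\notin I_0$ we have $\inf_k\nu_{jk}>0$, and hence $\sum_kk\,\ell(y_{jk})<\infty$. So we may add a small multiple of $\rho$ to $\mu$ at any level $l$. By monotone convergence, the derivative of $\mathcal S$ in this direction is
\[
\sum_j\rho_j\log(1/y_{jl})+\sum_j(B\rho)_j\sum_k\min(k,l)\,\ell(y_{jk}).
\]
In the second sum the terms with $j\notin I_0$ are bounded in $l$, and all other terms of both sums are nonnegative. Suppose $\rho_i>0$. If $\inf_ly_{il}=0$, the first sum is unbounded in $l$. Otherwise $i\in I_0$ and the second sum is infinite. Either case contradicts maximality.

Thus $v(\mu)=\delta$, the set $I_0$ is empty, and $u=M\ell(y)$ is bounded. We can now vary $\mu$ in the directions $\pm(e_{ik}-ke_{i1})$. Hence $\partial\mathcal S/\partial\mu_{ik}=-\log y_{ik}+(Bu)_{ik}$ equals $-k\xi_i$ for some real $\xi_i$, which is \eqref{eq:tree}. Finally $\xi_i<0$, because $y_{ik}\to0$ and $u$ is bounded.
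\end{proof}

From now until Section \ref{sec:leading} we fix a critical datum with $|\delta|=1$. Put
\[
\psi=M\mu,\qquad \lambda(g)=\mu\cdot Bg,\qquad \kappa=\sum_a\mu_a\nu_a(\mu_a+\nu_a)=\sum_ap_a^*(1+p_a^*)\nu_a^3 .
\]
Then $\inf\psi>0$ and $\lambda(Mz)=\nu\cdot z$. The relation $\mu=p^*\nu$ gives $L^*\psi=0$ and $\lambda L^*=0$.

\subsection{Continuing the tree series}
The next lemma uses only that $B$ is nonnegative off the diagonal and that $Q$ is connected.

\begin{lemma}\label{lem:max}
Consider a real solution of \eqref{eq:tree} with $x>0$. Let $g\in E$ satisfy $g\ge0$ and $Lg=M\eta$, where $\eta\ge0$ and $\|\eta\|<\infty$. Then either $g=0$, or else $\inf g>0$ and $\ker L\subseteq\C g$.
\end{lemma}

\begin{proof}
We have $g=Mz$ with $z=pBg+\eta\ge-2pg$. If $g_{ik}=0$, then \eqref{eq:M} gives
\[
-g_{i,k-1}-g_{i,k+1}\ge p_{ik}\sum_{j\ne i}B_{ij}g_{jk}.
\]
So the vanishing spreads and $g=0$. Suppose instead that $g>0$. If $\lim_kg_{ik}=v(z)_i$ were $0$, then \eqref{eq:M} would give $g_{ik}\le2\sum_{l>k}lp_{il}g_{il}$. For large $K$, the number $\sup_{k\ge K}g_{ik}$ would then be at most half of itself. Hence $\inf g>0$.

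Now let $g'\neq 0$ be a real element of $\ker L$, with its sign chosen so that $\theta=\sup g'/g>0$. The first part applies to $\theta g-g'$, whose infimum is $0$. So $g'=\theta g$.
\end{proof}

In particular $\ker L^*=\C\psi$. We now argue as for the minimal solution of a convex elliptic problem \cite{CR}.

\begin{lemma}\label{lem:branch}
The power series solution of \eqref{eq:tree} continues analytically along $x=tx^*$ for $0\le t<1$. Along this path $L$ is invertible and $u\le u^*$, and $u\to u^*$ as $t\to1$.
\end{lemma}

\begin{proof}
Call a real solution $(tx^*,u)$ with $0\le t\le1$ \emph{low} if $u\le u^*$. A low solution has $0\le\ell(y_a)\le u_a\le u_a^*$, and hence $y_a=O(x_a^*)$. So the low solutions form a compact set.

Take a low solution with $0<t<1$ and put $g=u^*-u$. Since $\ell(e^z)$ is convex in $z$,
\[
\ell(y_a^*)-\ell(y_a)\ge p_a\bigl(k_a\log(1/t)+(Bg)_a\bigr).
\]
So $Lg=M\eta$ with $\eta>0$, and Lemma \ref{lem:max} shows that $\inf g>0$ and $\ker L=0$. Both statements also hold at $t=0$. The implicit function theorem and compactness now continue the solution through low solutions to all $t<1$.

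It remains to see that a low solution with $t=1$ equals $u^*$. Convexity at $y^*$ gives $L^*(u-u^*)=M\eta$ with $\eta\ge0$. Applying $\lambda$ gives $\nu\cdot\eta=0$. So $\eta=0$, and $y=y^*$ by strict convexity.
\end{proof}

\subsection{The singularity}
Let $\DD$ be the polydisc $|x_i|<x_i^*$.

\begin{prop}\label{prop:fold}
There are functions $\Delta(\zeta)$ and $H_{s,h}(\zeta,\sigma)$, analytic near the origin, with the following properties.
\begin{enumerate}
\item[(a)] $\Delta$ is real for real $\zeta$, and $\Delta(\zeta)=-\delta\cdot\zeta-\mathfrak q(\zeta)+O(|\zeta|^3)$ with $\mathfrak q$ a positive definite quadratic form.
\item[(b)] Every $F_s$ converges absolutely at $x^*e^\zeta$ for small real $\zeta$ with $\Delta(\zeta)>0$. In particular it converges on $\DD$.
\item[(c)] For $s,h$ as in Lemma \ref{lem:graphs} and small $\zeta$ with $\operatorname{Re}\zeta<0$,
\[
(D^hF_s)(x^*e^\zeta)=\Delta^{-\beta}H_{s,h}\bigl(\zeta,\sqrt\Delta\bigr),\qquad H_{s,h}(0,0)=\Gamma(\beta)\,\omega_s\,\kappa^{(s-1)/2}.
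\]
\item[(d)] Our datum belongs to a continuous family of critical data, one for each direction near $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\lambda(\psi)=\nu\cdot\mu>0$, we have $E=\C\psi\oplus\ker\lambda$, and $L^*$ is invertible on $\ker\lambda$. Write $x=x^*e^\zeta$ and $u=u^*+\tau\psi+\tilde u$ with $\tilde u\in\ker\lambda$. The component of \eqref{eq:tree} in $\ker\lambda$ determines $\tilde u$ as an analytic function of $(\zeta,\tau)$. Its linear part $\tilde u_1$ depends only on $\zeta$. The remaining equation is $R=0$, where $R(\zeta,\tau)=\lambda(M\ell(y)-u)$. Expanding $\ell(y_a)$ in powers of $\log(y_a/y_a^*)$ and using $\mu=p^*\nu$, we find
\[
R=\delta\cdot\zeta+\frac12\sum_{a=(i,k)}\nu_ap_a^*(1+p_a^*)\bigl(k\zeta_i+(B\tilde u_1)_a+\tau\nu_a\bigr)^2+\text{higher terms}.
\]
The quadratic part is positive definite. Indeed, if it vanishes then $\zeta=0$, because $B\tilde u_1$ and $\nu$ are bounded in $k$, and then $\tau=0$. The coefficient of $\tau^2$ is $\kappa/2$.

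Let $\tau_0(\zeta)$ solve $\partial_\tau R=0$, and put $\Delta(\zeta)=-R(\zeta,\tau_0(\zeta))$. This gives (a). By the Morse lemma with parameters, $R=\sigma^2-\Delta(\zeta)$ in real analytic coordinates $(\zeta,\sigma)$, with $\partial_\tau\sigma=-\sqrt{\kappa/2}$ at the origin. On the path of Lemma \ref{lem:branch} we have $\Delta\sim1-t$ and $\tau\psi+O(1-t)=u-u^*\le0$. So $\sigma=+\sqrt\Delta$ there.

By construction $L\,\partial_\tau u=-\partial_\tau R\cdot\psi/\lambda(\psi)$. Thus the Schur complement of the $\ker\lambda$ block of $L$ is $-\partial_\tau R/\lambda(\psi)=-2\sigma\,\partial_\tau\sigma/\lambda(\psi)$. It follows that $\sigma L^{-1}$ is analytic in $(\zeta,\sigma)$, and at the origin it is the operator $g\mapsto\lambda(g)\psi/\sqrt{2\kappa}$. So $\sigma G_{ab}$ and $\sigma\tilde k_a$ are analytic, with values
\[
\frac{\nu_a\nu_b}{\sqrt{2\kappa}}\qquad\text{and}\qquad\frac{\nu_a\|\mu\|}{\sqrt{2\kappa}}=\frac{\nu_a}{\sqrt{2\kappa}}
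\]
at the origin. Let $H_{s,h}$ be $\sigma^{2\beta}$ times the right side of \eqref{eq:graphs}. It is analytic, and only trivalent graphs with all marks $0$ contribute at the origin. For these the sum over labels factors, with a factor $\kappa$ for each vertex. Hence $H_{s,h}(0,0)=e_{s,h}\kappa^{2s-2+h}(2\kappa)^{-\beta}$, which is the value stated in (c).

For small real $\zeta$ with $\Delta(\zeta)>0$, we have now continued $D^3F_0$ analytically along the segment from $0$ to $x^*e^\zeta$. Its coefficients are nonnegative, so it converges at $x^*e^\zeta$ by Pringsheim's theorem. The condition on $\zeta$ is open, so the bound after \eqref{eq:Fs} gives (b). For small $\zeta$ with $\operatorname{Re}\zeta<0$ we have $\operatorname{Re}\Delta>0$ by (a), and (c) follows by analytic continuation.

For (d), take a real zero of $\Delta$ and $\sigma=0$. Then $\psi'=\partial_\tau u$ lies in $\ker L$, and $B\psi'$ is uniformly close to $\nu$. So $\mu'=pB\psi'$ is positive and $M\mu'=\psi'$, which gives a critical datum. The hypersurface $\Delta=0$ is the image of the set of nearby solutions at which $L$ is singular. Hence (a), applied to the new datum, shows that its direction is normal to this hypersurface. Since $\mathfrak q$ is definite, the normal direction is a local coordinate on the hypersurface.
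\end{proof}

We record two consequences. Integrating (c) for $(s,h)=(0,3)$ shows that $DF_0(x^*)<\infty$. Now integrate (c) for $(s,h)=(1,1)$, and recall that $F_1+\frac12DF_0$ has nonnegative coefficients. This gives
\begin{equation}\label{eq:F1}
\sum_d\bigl|[x^d]F_1\bigr|\,(tx^*)^d\le\frac14\log\frac1{1-t}+O(1).
\end{equation}

\section{Cancelling the Signs}\label{sec:signs}

\subsection{A positive formula}
For $P\in\Z$ and $n\in\N$ put
\[
\qbin{P+n}{n}=\prod_{j=1}^n\frac{q^{(P+j)/2}-q^{-(P+j)/2}}{q^{j/2}-q^{-j/2}}
=\sum_{n'+n''=n}\frac{q^{P(n'-n'')/2}}{(q^{-1})_{n'}(q)_{n''}},
\]
where the second equality is the $q$-binomial theorem. Fix $\iota\in\{0,1\}$, write $P_a=(BMm)_a+\iota k_a$, and define
\begin{equation}\label{eq:N}
N^\iota(x,q)=\sum_mx^{v(m)}q^{\iota\|m\|/2}\prod_a\qbin{P_a+m_a}{m_a}.
\end{equation}
Splitting $m=m'+m''$ as above gives $N^\iota(x,q)=Z(q^\iota x,q)\,Z(x,q^{-1})$. Factorizations of this kind are due to Mozgovoy \cite{Moz}. Writing $N^\iota=\sum_j\hbar^jN^\iota_j$, we obtain
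\begin{equation}\label{eq:logN}
\log N^0=2\sum_{s\text{ odd}}\hbar^{s-1}F_s,\qquad \log N^1_0=2F_1+DF_0 .
\end{equation}

Call $m$ \emph{admissible} if all $P_a\ge0$. For Dynkin diagrams, identities like the next one were conjectured in \cite{HKOTY} and proved by Di Francesco and Kedem \cite{DK1,DK2}. We follow their use of the quantum $Q$-system, and check the required polynomiality directly for an arbitrary quiver.

\begin{prop}\label{prop:MN}
If $Bv\ge0$, then the inadmissible $m$ contribute $0$ to the coefficient of $x^v$ in \eqref{eq:N}.
\end{prop}

\begin{proof}
Join each vertex by one arrow to its own new vertex with one loop, and extend $v$ by zero. This does not change the claim, and it replaces $B$ by $\left(\begin{smallmatrix}B&1\\1&0\end{smallmatrix}\right)$. So we may assume that $B$ is invertible over $\Z$. Put $\langle\ba,\bb\rangle=\ba\cdot B^{-1}\bb$.

Write $m_l,P_l\in\Z^I$ for the components of level $l$. For large $l$ we have $P_l\ge Bv\ge0$. Group the inadmissible $m$ by the largest $k$ with $P_k\not\ge0$ and by $(m_l)_{l>k}$. Within a group $P_k$ and $P_{k+1}$ are fixed, and there is a vertex $i$ with $P_{ik}<0\le P_{i,k+1}$. This vertex has no loop, since otherwise row $i$ of $B$ is nonnegative. For arbitrary $m_1,\dots,m_k\in\N^I$, define $P_{k-1},\dots,P_0$ by
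\[
P_{l-1}=2P_l-P_{l+1}-Bm_l .
\]
Then $P_0=(k+1)P_k-kP_{k+1}-B\sum_{l\le k}lm_l$. By \eqref{eq:M}, the group consists exactly of the choices with $P_0=0$. So we must prove that
\begin{equation}\label{eq:vanish}
\sum_{m_1,\dots,m_k:\ P_0=0}\ \prod_{l=1}^k\prod_j\qbin{P_{jl}+m_{jl}}{m_{jl}}=0 .
\end{equation}

Take symbols $U(\ba,\bb)$ for $\ba,\bb\in\Z^I$, with
\[
U(\ba,\bb)U(\ba',\bb')=q^{(\langle\ba,\bb'\rangle-\langle\bb,\ba'\rangle)/2}\,U(\ba+\ba',\bb+\bb').
\]
Let $\mathbb T$ be the algebra of series in these symbols that are supported on finitely many translates of the free monoid generated by all $(0,Be_j)$ and $(-Be_j,Be_j)$. A family in $\mathbb T$ is \emph{summable} if it has a common support of this kind and each symbol occurs in finitely many members. Define
\[
\Theta U(\ba,\bb)=\sum_{\bn\in\N^I}\prod_j\qbin{-\bb_j-1+\bn_j}{\bn_j}\,U(-\bb,\ \ba+2\bb+B\bn).
\]
The map $(\ba,\bb)\mapsto(-\bb,\ba+2\bb)$ preserves the skew form and embeds the monoid in itself. So $\Theta$ extends to $\mathbb T$ and respects summable families. It is multiplicative by the $q$-Vandermonde identity
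\[
\sum_{n'+n''=n}q^{(c'n''-c''n')/2}\qbin{c'-1+n'}{n'}\qbin{c''-1+n''}{n''}=\qbin{c'+c''-1+n}{n}.
\]
By induction on $k$,
\begin{equation}\label{eq:iterate}
\Theta^kU(P_{k+1}+\one,-P_k-\one)=\sum_{m_1,\dots,m_k}\ \prod_{l=1}^k\prod_j\qbin{P_{jl}+m_{jl}}{m_{jl}}\,U(P_1+\one,-P_0-\one).
\end{equation}

Call $U(\ba,\bb)$ \emph{good} if $\ba_i,\bb_i\ge0$. The symbol on the left of \eqref{eq:iterate} is good. Put $\be=e_i$ and $\bc=B\be+2\be$, so that $\bc\ge0$ and $\bc_i=0$. Let $\mathcal A$ be the smallest subalgebra, closed under summable families, that contains the good symbols and
\[
Y=\Theta U(0,\be)=U(-\be,2\be)-U(-\be,\bc),\qquad Y'=U(0,-\be)-U(-B\be,-\be).
\]
We check on these generators that $\Theta\mathcal A\subseteq\mathcal A$.

A good symbol is a scalar multiple of $U(\ba,\bb)U(0,\be)^n$ with $n\ge0$, $\ba_i\ge0$ and $\bb_i=0$. In $\Theta U(\ba,\bb)$ only terms with $\bn_i=0$ occur, and they are good. Next, the sum for $\Theta Y'$ telescopes to $-U(\be,-\bc)$, and this symbol is good.

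For $\Theta Y$, write $\equiv$ for equality modulo finite combinations of good symbols. The terms of $\Theta U(-\be,\bc)$ have $\bn\le\bc$, so $(B\bn)_i\ge1$ unless $\bn=0$. Hence $\Theta U(-\be,\bc)\equiv U(-\bc,2\bc-\be)$. We also have $U(0,-\be)=\Theta U(-\be,0)$ and
\[
Y^2=\Theta U(0,2\be)=U(-2\be,4\be)-(q^{1/2}+q^{-1/2})U(-2\be,2\be+\bc)+U(-2\be,2\bc).
\]
Therefore
\[
Y^2U(0,-\be)=q^{\langle\be,\be\rangle}\Theta U(-\be,2\be),\qquad Y^2U(-B\be,-\be)\equiv q^{\langle\be,\be\rangle}U(-\bc,2\bc-\be).
\]
So $\Theta Y\equiv q^{-\langle\be,\be\rangle}Y^2Y'$, and $\Theta Y\in\mathcal A$. We conclude that the element \eqref{eq:iterate} lies in $\mathcal A$.

Finally, $\mathbb T$ acts on the series in $z^{\bn}$, $\bn\in\Z^I$, that are supported on finitely many translates of $B\N^I$, by
\[
U(\ba,\bb)z^{\bn}=q^{\langle\ba,\,2\bn+\bb+\one\rangle/2}z^{\bn+\bb}.
\]
Here $Y'z^{\bn}=(1-q^{-\bn_i})z^{\bn-\be}$, so $\mathcal A$ preserves the series supported on $\bn_i\ge0$. Apply \eqref{eq:iterate} to $z^0$. The coefficient of $z^{-\one}$ must vanish, and it is the left side of \eqref{eq:vanish}.
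\end{proof}

\subsection{There are no other singularities}
Call a function on $\DD$ \emph{smooth away from $x^*$} if all its derivatives extend continuously to $\overline\DD\setminus\{x^*\}$.

\begin{lemma}\label{lem:smooth}
Every $N^\iota_j$ is smooth away from $x^*$.
\end{lemma}

\begin{proof}
We drop the stars from $y^*$ and $p^*$, and write $n=\|m\|$. For admissible $m$ put
\[
T(m)=(x^*)^{v(m)}\prod_a\binom{P_a+m_a}{m_a}=e^{\iota\|\ell(y)\|}\prod_a\binom{P_a+m_a}{m_a}y_a^{m_a}(1-y_a)^{P_a},
\]
where the second equality is \eqref{eq:tree}. Put $T(m)=0$ for every other integer vector $m$.

An admissible $m$ contributes $T(m)\rho_j(m)(x/x^*)^{v(m)}$ to $N^\iota_j$, for a certain factor $\rho_j(m)$. In the logarithm of the ratio of a $q$-binomial coefficient to the ordinary one, each power of $\hbar$ has as coefficient a polynomial in $(P_a,m_a)$ divisible by $m_a$. So $\rho_j(m)$ is a polynomial in $m$ of size $O(n^{C_j})$, for a constant $C_j$.

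\emph{Step 1: concentration.} Each factor of the last product is a binomial probability. Suppose that $|m_a-p_aP_a|>n^{0.8}$ for some $a$ with $k_a\le\log^2n$. Then Hoeffding's inequality gives $T(m)=O(e^{-cn^{0.6}})$ for some $c>0$. The same bound holds if the sum of $k_am_a$ over $k_a>\log^2n$ exceeds $n^{0.8}$. Indeed, each factor is at most $y_a^{m_a/2}(1-\sqrt{y_a})^{-P_a}$, and $y_a$ decays exponentially. There are only $e^{O(\sqrt n)}$ vectors $m\ge0$ of norm $n$, so the total of these terms is smaller than any power of $n$. We call them negligible.

Every other admissible $m$ has $\|m-pBMm\|=O(n^{0.85})$, and so $L^*Mm=O(n^{0.85})$ in $E$. Since $\ker L^*=\C\psi$, we get $Mm=\theta\psi+O(n^{0.85})$ for some $\theta$, and then $\|m-\theta\mu\|=O(n^{0.85})$. Since $\|\mu\|=1$, it follows that $\|m-n\mu\|=O(n^{0.85})$.

Call $m\ge0$ \emph{typical} if $\|m-n\mu\|\le n^{0.9}$. For large $n$, a typical $m$ has $P_a\ge cn$ for all $a$, and $Bv(m)>0$. By Proposition \ref{prop:MN}, the sum of $T(m)$ over typical $m$ of norm $n$ is at most $\sum_{|v|=n}|[x^v]N_0^\iota|(x^*)^v$. This is $O(n^{1/2})$, by \eqref{eq:logN} and by \eqref{eq:F1} with $t=e^{-1/n}$.

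\emph{Step 2: removing the inadmissible terms.} For each direction $\delta'\ne\delta$ there is a small real $\zeta$ with $\Delta(\zeta)>0$ and $\delta'\cdot\zeta>0$. The series $N^\iota_j$ converges absolutely at $x^*e^\zeta$, by Proposition \ref{prop:fold}(b). By compactness, $(x^*)^v[x^v]N^\iota_j$ is exponentially small on the set where $Bv\not\ge0$. The admissible terms on this set are negligible. By Proposition \ref{prop:MN}, we may therefore replace $N^\iota_j$ by the sum of its admissible terms.

\emph{Step 3: differences.} Fix $i\in I$, and let $e=e_{i1}$. Multiplying the series by $(1-x_i/x_i^*)^K$ replaces $T\rho_j$ by its $K$-th difference in the direction $e$, up to a shift. If $m$ is not typical, then $T(m),\dots,T(m+Ke)$ are all negligible for large $n$.

If $m$ is typical, use Gamma functions to extend $T(m+ze)$ to the disc $|z|\le n^{0.1}$. Throughout the disc, $\sum_a|m_a/P_a-p_a|=O(n^{-0.1})$ at the point $m+ze$. So by Stirling's formula the logarithmic derivative in $z$ is
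\[
\xi_i+\sum_{i'}B_{ii'}\sum_k\ell(y_{i'k})-\log y_{i1}+O(n^{-0.1}).
\]
The main term vanishes by \eqref{eq:tree}. Hence $(T\rho_j)(m+ze)=O(T(m)n^{C_j})$ on the disc. By Cauchy's estimate, the $K$-th difference is $O(T(m)n^{C_j-K/10})$.

The differences at all $m$ of norm $n$ thus have total size $O(n^{C_j+1/2-K/10})$. For large $K$, the function $(1-x_i/x_i^*)^KN^\iota_j$ therefore has any given number of continuous derivatives on $\overline\DD$. As $i$ was arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{prop:smooth}
The series $DF_0$, and the series $F_s$ for odd $s$, are smooth away from $x^*$.
\end{prop}

\begin{proof}
By \eqref{eq:logN} and \eqref{eq:F1}, we have $|N^0_0(tx)|\ge c(1-t)^{1/2}$ for $x\in\overline\DD$. At a zero $x\ne x^*$, Lemma \ref{lem:smooth} would give $N^0_0(tx)=O(1-t)$. So $N^0_0$ has no zero on $\overline\DD\setminus\{x^*\}$. Neither has $N^1_0$, since $DF_0$ is bounded. Now use \eqref{eq:logN}.
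\end{proof}

\section{The Leading Terms}\label{sec:leading}

\subsection{The limit law}
By $W$-invariance it suffices to prove Theorem A for $\delta\in\cF^\circ$. There it takes the following more explicit form.

\begin{theorem}\label{thm:main}
Let $n=|d|\to\infty$ with $d/n\to\delta\in\cF^\circ$, and let $\kappa=\sum_a\mu_a\nu_a(\mu_a+\nu_a)$ for a critical datum of direction $\delta$. Then $A_d(1)\sim Cn^{-(r+4)/2}e^{\varphi(d)}$ for some $C>0$ depending only on $Q$ and $\delta$. Moreover $X_d/\sqrt{\kappa n^3}\to\cB$ in distribution and with all moments.
\end{theorem}

\begin{proof}
For each $d$ we use the datum of direction $d/n$ from Proposition \ref{prop:fold}(d). All the preceding estimates are uniform over a small compact part of that family. Indeed, $\Delta$ and $H_{s,h}$ come from the implicit function theorem, so they vary continuously on a neighborhood of fixed size. The other constants depend only on bounds for $\xi$, $u^*$, $\nu$, $1/\nu$ and the inverse of $L^*$ on $\ker\lambda$. We may thus compute as if $d=n\delta$, with data that converge to those of the limit direction. Note that $(x^*)^{-d}=e^{\varphi(d)}$.

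Let $s$ be zero or odd, and choose $h\ge3$ so that $\beta>r+1$. With $\zeta=-\one/n+\mathrm i\phi$, Cauchy's formula gives
\[
n^he^{-\varphi(d)}[x^d]F_s=\frac1{(2\pi)^r}\int_{[-\pi,\pi]^I}(D^hF_s)(x^*e^\zeta)\,e^{-d\cdot\zeta}\,d\phi .
\]
Split the integral with a smooth cutoff equal to $1$ near $\phi=0$. By Proposition \ref{prop:smooth} and integration by parts, the outer part is smaller than any power of $n$.

In the inner part use Proposition \ref{prop:fold}(c), and substitute $\phi=\theta\one/n+\eta/\sqrt n$ with $\delta\cdot\eta=0$. The Jacobian is a constant times $n^{-(r+1)/2}$, and $e^{-d\cdot\zeta}=e^{1-\mathrm i\theta}$. By Proposition \ref{prop:fold}(a),
\[
n\Delta\to1-\mathrm i\theta+\mathfrak q(\eta),\qquad |n\Delta|\ge c\,(1+|\theta|+|\eta|^2).
\]
So dominated convergence applies. Since
\[
\int_\R e^{1-\mathrm i\theta}\bigl(1-\mathrm i\theta+\mathfrak q(\eta)\bigr)^{-\beta}d\theta=\frac{2\pi e^{-\mathfrak q(\eta)}}{\Gamma(\beta)},
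\]
we obtain
\[
[x^d]F_s\sim C'\,\omega_s\,(\kappa n^3)^{s/2}\,n^{-(r+4)/2}e^{\varphi(d)},
\]
where $C'>0$ does not depend on $s$.

We have $A_{d/j}(1)\le F_0(x^*)e^{\varphi(d)/j}$, so the terms of \eqref{eq:Fs} with $j\ge2$ are exponentially smaller. The case $s=0$ now gives the asymptotics of $A_d(1)$. For odd $s$, \eqref{eq:airy} gives $\EE\Ber_s(X_d)\sim(\kappa n^3)^{s/2}\,\EE\cB^s$. As $\Ber_s$ is monic and $X_d\ge0$, the odd moments of $X_d/\sqrt{\kappa n^3}$ tend to those of $\cB$.

In particular all moments are bounded, and every subsequential limit $X\ge0$ has the odd moments of $\cB$. These are the moments of the image of the measure $X\,d\mathbb P$ under $X\mapsto X^2$. They determine that measure, because $\cB^2$ has an exponential moment. So $X$ and $\cB$ have the same law on $(0,\infty)$, and hence the same law. The even moments converge by uniform integrability.
\end{proof}

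\subsection{The growth rate}
To reach the walls of $\cF$ we use one more result. Davison, Hennecart and Schlegel Mejia \cite[Theorem 1.2 and \S1.3]{DHS}, confirming a conjecture of Bozec and Schiffmann \cite{BS}, proved the following. There is a $\Z^I$-graded generalized Kac--Moody algebra $\mathfrak g$ for the form $-B$, whose real simple roots are the vertices without loops, with $\dim\mathfrak g_d=A_d(1)$ for all nonzero $d\ge0$.

\begin{lemma}\label{lem:rate}
If $d\in\cF$ is an imaginary root, then $\frac1n\log A_{nd}(1)\to\varphi(d)$.
\end{lemma}

\begin{proof}
Neither side changes if we replace $Q$ by the support of $d$, so let $d>0$. If $Bd=0$, then $Q$ is tame and $A_{nd}(q)=q+r-1$. Pairing with $d$ shows that $BM\mu\ge0$ forces $BM\mu=0$, so $\varphi(d)=0$ as well.

Otherwise let $J=\{i:(Bd)_i=0\}\ne I$. Restrict $B$ and $d$ to $J$. Then $B_Jd_J\le0$, and this vector is nonzero on each component of $J$. So $J$ is a union of Dynkin diagrams, by Vinberg's criterion. Let $\rho\ge0$ be supported on $J$, with $(B\rho)_j=-1$ for $j\in J$. Then $d_\epsilon=d-\epsilon\rho\in\cF^\circ$ for small $\epsilon>0$.

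A critical datum of direction $d_\epsilon$ gives $A_{nd}(1)\le F_0(x^*)e^{-nd\cdot\xi}$. Here $-d\cdot\xi\le(1+O(\epsilon))\varphi(d_\epsilon)$, because $d\le(1+O(\epsilon))d_\epsilon$ and $\xi<0$.

For the lower bound, the sum of the $\mathfrak g_{d'}$ over $d'\in nd+\Z^J$ is an integrable module for the semisimple Lie algebra of $J$. Its weights lie in the root lattice, its weight spaces are the $\mathfrak g_{d'}$, and $\mathfrak g_{nd}$ has weight zero. In such a module the zero weight has the largest multiplicity. So $A_{nd}(1)\ge A_{d'}(1)$ for $d'=nd-\lfloor n\epsilon\rho\rfloor$. By Theorem \ref{thm:main}, $\frac1n\log A_{d'}(1)\to\varphi(d_\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\mathcal Z$ be the set of positive real multiples of imaginary roots. By Lemma \ref{lem:rate}, the limit defines a homogeneous $W$-invariant function $f\ge0$ on $\mathcal Z$, equal to $\varphi$ on $\mathcal Z\cap\cF$.

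We first show that $f(d^n)\to\varphi(d)$ whenever $d^n\in\mathcal Z$ tends to a point $d\in\cF$. The translate of $d^n$ in $\cF$ is reached by reflections that lower coordinates. So $f(d^n)\le\varphi(d^n)\to\varphi(d)$.

For the other inequality, let $I^+$ be the union of the components of the support of $d$ on which $Bd$ is not identically zero. The function $\varphi$ is additive over components of the support, so $\varphi(d)=\varphi(d|_{I^+})$. Let $J=\{i\in I^+:(Bd)_i=0\}$, and let $I'$ be the set of vertices neither in $I^+$ nor adjacent to it. The Weyl group $W_J$ is finite, fixes $d$, and commutes with $W_{I'}$.

Let $\hat d^n$ minimize $|\cdot|$ on the orbit $W_JW_{I'}d^n$. Then $B\hat d^n\ge0$ on $J\cup I'$, and $\hat d^n\to d$ outside $I'$. For $i\in I^+\setminus J$ we get $(B\hat d^n)_i\to(Bd)_i>0$. Any remaining vertex $i$ has $d_i=0$ and has a neighbor in $I^+$, so again $(B\hat d^n)_i>0$ for large $n$. Thus $\hat d^n\in\cF$ for large $n$, and
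\[
f(d^n)=\varphi(\hat d^n)\ge\varphi(\hat d^n|_{I^+})\to\varphi(d).
\]

Now let $d$ be any point of $\overline{\mathcal Z}$. The closure of $Wd$ lies in $\R^I_{\ge0}$, and a point $d'$ minimizing $|\cdot|$ on it lies in $\cF$. Given $\epsilon>0$, choose an open neighborhood of $d'$ on which $|f-\varphi(d')|<\epsilon$ wherever $f$ is defined. Some $W$-translate of this neighborhood contains $d$. Hence $f$ extends continuously to $\overline{\mathcal Z}$, and the extension agrees with $\varphi$ on $\overline{\mathcal Z}\cap\cF$. We extend it by $\varphi$ to $\cF$, and by Tietze's theorem to $\R^I$.
\end{proof}

\section{Examples and Questions}

\begin{example}
If $Q$ is wild and has a loop at every vertex, then every positive vector is regular. For the $g$-loop quiver with $g\ge2$, we get $A_d(1)\sim Cd^{-5/2}e^{d\varphi(1)}$ and the Airy law as $d\to\infty$. The factor $d^{-5/2}$ is the one already present in the tree count $2^{d-1}d^{d-2}/d!$ of \cite{HeRV,Kin}.
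\end{example}

\begin{example}
Some hypothesis on the direction is needed. Let $Q$ have two vertices joined by an arrow, with one loop at the first vertex. Then $\cF^\circ=\{d_1>2d_2>0\}$, so the quiver varieties of dimension vector $(3n+1,n)$ obey the Airy law. The vectors $(n,1)$ give the Hilbert schemes of points in the plane. Their limit direction is not regular, and their Betti numbers follow the Gumbel distribution \cite[\S4.3]{HRV}.
\end{example}

Theorem B covers all imaginary roots, but Theorem A does not cover directions on a wall. An example is $(2,3)$ for the Kronecker quiver with three arrows. Our proof uses $B\delta>0$ both to obtain $x^*_i<1$ and to apply Proposition \ref{prop:MN} to all directions near $\delta$.

\begin{question}
Does $X_{nd}/n^{3/2}$ converge to a multiple of $\cB$ for every imaginary root $d$ with $d\cdot Bd>0$?
\end{question}

Theorem A describes sums of coefficients over ranges of length comparable to $|d|^{3/2}$. It would be good to know the individual coefficients as well.

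\begin{question}
Do the individual coefficients of $A_d(q)$, after rescaling, converge to the density of $\cB$?
\end{question}

\end{document}
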